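\documentclass[12pt]{article}
\usepackage{amsthm}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\mob}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{The number of groups of order $p^n$ encodes the point counts of all varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{dSVL} du Sautoy and Vaughan-Lee studied a class two group $G_p$ of
order $p^9$ built from the elliptic curve $y^2=x^3-x$. They proved that the
number of its immediate descendants of order $p^{10}$ and exponent $p$ is not
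PORC (polynomial on residue classes). This number is given by one of four
polynomials, and the choice depends on whether a particular pair of equations
can be solved in $\F_p$.

Their theorem concerns one group and one system of equations, and the
irregularity might cancel in the total number $f(p,n)$ of groups of order
$p^n$. We show that for large $n$ the total is irregular, and that
\emph{every} system of equations can be detected in it.

Let $f_{c,e}(p,n)$ be the number of groups of order $p^n$ with class at most
$c$ and exponent dividing $p^e$. We allow $c$ and $e$ to be infinite, so that
$f=f_{\infty,\infty}$. If $X$ is a finite system of polynomial equations over
$\mathbb{Z}$, let $N_X(p)$ be the number of its solutions over $\F_p$. Let $\K$
be the field of rational functions of $p$ with rational coefficients. We say
that a function $G$ of the prime $p$ can be \emph{read off} from a function $F$
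if there are integer valued functions $F=F_0,F_1,\ldots,F_t=G$ such that each
$F_j$ with $j\geq1$ differs by $O(1/p)$ from a $\K$-linear combination of
$F_0,\ldots,F_{j-1}$. So, for large $p$, one passes from $F(p)$ to $G(p)$ by a
fixed sequence of linear operations and roundings to the nearest integer.

\begin{theorem}\label{main}
Let $3\leq c\leq\infty$ and $1\leq e\leq\infty$, and let $X$ be any finite
system of polynomial equations over $\mathbb{Z}$.
\begin{enumerate}
\item Every infinite set of positive integers contains elements
$n_1,\ldots,n_t$ such that, for some $r_1,\ldots,r_t\in\K$,
\[
N_X(p)=\sum_{i=1}^t r_i(p)\,f_{c,e}(p,n_i)+O(1/p).
\]
\item For every sufficiently large $n$, the function $N_X(p)$ can be read off
from the single function $f_{c,e}(p,n)$.
\end{enumerate}
In particular, both statements hold for $f(p,n)$.
\end{theorem}

Higman conjectured that $f(p,n)$ is PORC for each $n$. Theorem \ref{main} shows
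that for large $n$ it is not a polynomial on even one residue class containing
infinitely many primes. Splitting conditions in number fields, as used in
\cite{dSVL}, do not help either.

\begin{corollary}\label{density}
For every sufficiently large $n$ and every polynomial $P$, the primes with
$f(p,n)=P(p)$ have density zero. The same holds for $f_{c,e}$ whenever
$c\geq3$.
\end{corollary}

\begin{proof}
Let $X$ be the equation $y^2=x^3+x+1$, and let $n$ be as in part 2 of the
theorem. We may assume that the set $\Pi$ of primes in question is infinite, so
that $P$ has rational coefficients. Suppose that an integer valued function is
$r(p)+O(1/p)$ on $\Pi$, where $r\in\K$. The values of the polynomial part of $r$
have bounded denominators, so the function equals this polynomial part for all
large $p\in\Pi$. By induction $N_X(p)$ is a polynomial for large $p\in\Pi$, and
Hasse's bound then makes $a_p=p-N_X(p)$ constant for large $p\in\Pi$. The curve
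has $j$-invariant $6912/31$, so it has no complex multiplication. For such a
curve the primes at which $a_p$ takes a given value have density zero, by a
theorem of Serre \cite[\S8]{serre}.
\end{proof}

\begin{corollary}
For every sufficiently large $n$, the number of immediate descendants of order
$p^n$ and exponent $p$, summed over all class two groups of exponent $p$,
agrees with any given polynomial only on a set of primes of density zero.
\end{corollary}

\begin{proof}
The sum is $f_{3,1}(p,n)-f_{2,1}(p,n)$. The second term is PORC by Higman's
theorem \cite{higman,VLporc}, so we can apply Corollary \ref{density} on each
residue class.
\end{proof}

Since $f_{2,1}$ is PORC, the bound $c\geq3$ is best possible for groups of
exponent $p$. We do not obtain a numerical bound for ``sufficiently large'', and
in particular we do not decide whether $f(p,10)$ is PORC.

\section{Background}

Higman \cite{higman} proved that the groups of order $p^n$ with central
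elementary abelian Frattini subgroup are counted by a PORC function. Evseev
\cite{evseev} showed that it is enough for the Frattini subgroup to be central.
The classifications in \cite{NOV,OV} complete the verification of the
conjecture for $n\leq7$. For general $n$, du Sautoy \cite{duS} expressed
$f(p,n)$ in terms of the numbers of points mod $p$ on certain varieties.
Theorem \ref{main} can be viewed as a converse to this.

Following \cite{dSVL}, Lee \cite{lee} found a non-PORC family of descendants of
order $p^9$, and Stanojkovski and Voll \cite{SV} explained the automorphisms of
$G_p$ by means of torsion points on the curve. However Vaughan-Lee \cite{VL9}
showed that the total number of class three groups of order $p^9$ and exponent
$p$ is PORC, so cancellation is a real obstacle. The closest results to ours in
the literature are due to du Sautoy and Lee, who count two generator groups of
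exponent $p$ and class at most eight with a naturally graded Lie algebra. Their
count is not PORC at order $p^{13}$ \cite{dSL1}, and they announce in
\cite{dSL2} that at order $p^{14}$ it involves a curve of genus two. They point
out that possible cancellation prevents a conclusion about $f(p,n)$.

Theorems saying that a counting problem involves all varieties have their
origin in the work of Mn\"ev \cite{mnev} and of Belkale and Brosnan \cite{BB},
which rests on von Staudt's constructions in the projective plane. We use these
constructions in Section 9. Rossmann \cite{rossmann} proved an approximation
theorem of this kind for orbits and conjugacy classes of unipotent groups.

We also need to know what most groups of order $p^n$ look like. The basic
method is due to Sims \cite{sims}; see \cite[Chapter 5]{BNV}. Li and Qiao
\cite{LQ} and Su and Xia \cite{SX} recently showed that all but a proportion
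$p^{-\varepsilon n^2}$ of the groups lie in Higman's family. We need a version
in which $\varepsilon$ is replaced by an arbitrarily large constant, at the
cost of enlarging the family. This is proved in Section 4.

The proof of Theorem \ref{main} runs as follows. We regard $f_{c,e}(p,n)$ as a
weighted count of Lie rings with an automorphism. Typically the automorphism is
close to a scalar $\lambda$ on the generators, and to $\lambda^2$ on the centre.
If the deviation is bounded then the count has an exact formula in the two
multiplicities, valid even when they are small (Section 5). All coefficients of
this formula can be recovered from the leading terms of $f_{c,e}(p,n)$ for
large $n$. So we recover the counts in which the multiplicities at one
eigenvalue are prescribed. The argument can then be applied to these counts,
and so on, until we control as many eigenvalues as we wish (Sections 6--8).
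This is enough to isolate the Lie algebras which describe a given configuration
of points and lines (Section 9).

\section{Lie rings with an automorphism}

Fix $c\geq3$ and $e\geq1$. A \emph{Lie ring} will always be nilpotent, of
$p$-power order, of class at most $c$, and of exponent dividing $p^e$. For $p>n$
the Lazard correspondence \cite{lazard} shows that there are $f_{c,e}(p,n)$ Lie
rings of order $p^n$. The \emph{length} of $L$ is $\ell(L)=\log_p|L|$. We put
\[
\Phi(L)=pL+[L,L],\qquad S(L)=\{z\in L:pz=0,\ [z,L]=0\},
\]
and we write $\gamma_d=|\mathrm{GL}(d,p)|$. An estimate $O(p^a)$ refers to
$p\to\infty$ with all other parameters fixed. In terms such as $O(n^2)$ the
constant is independent of both $p$ and $n$.

A \emph{pair} is a Lie ring together with an automorphism, always called $g$.
Homomorphisms and automorphisms of pairs must commute with $g$. The \emph{mass}
of a collection of structures is the sum of $1/|\Aut|$ over their isomorphism
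classes. By the class equation, the pairs with a given underlying Lie ring have
mass $1$. So for $p>n$ the pairs of length $n$ have mass $f_{c,e}(p,n)$.

The \emph{eigenvalues} of a pair $L$ are the $\ell(L)$ eigenvalues in
$\overline{\F}_p$ of $g$ on the factors $p^iL/p^{i+1}L$. For
$\lambda\in\F_p^*$ let $\F(\lambda)$ be the pair of order $p$ with
$g=\lambda$, and let $S_\lambda(L)$ be the $\lambda$-eigenspace of $S(L)$. Put
\[
d_\lambda(L)=\dim\Hom(L,\F(\lambda)),\qquad
D_\lambda(L)=d_\lambda(L)+\varepsilon_\lambda,
\]
where $\varepsilon_\lambda=1$ if $\lambda=1$ and $e>1$, and
$\varepsilon_\lambda=0$ otherwise. (Multiplication by $p$ behaves like an extra
generator with eigenvalue $1$.)

For a pair $Q$ let $H(Q)$ be the $\F_p$-space of classes of central extensions
of Lie rings $0\to\F_p\to E\to Q\to0$. The bounds on class and exponent are
preserved by Baer sums, so this is indeed a vector space. The automorphism $g$
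acts on it by pullback, and we let $h_\mu(Q)$ be the dimension of the
$\mu$-eigenspace. A class lies in this eigenspace exactly when $g$ lifts to an
automorphism of $E$ acting as $\mu$ on $\F_p$. If $V$ is elementary abelian,
then taking commutators and $p$-th multiples gives
\begin{equation}\label{HV}
H(V)=(\Lambda^2V)^*\ \text{ if }e=1,\qquad
H(V)=(\Lambda^2V)^*\oplus V^*\ \text{ if }e>1.
\end{equation}

\begin{lemma}\label{hbounds}
Let $Q$ be a pair with eigenvalues $\theta_1,\ldots,\theta_m$.
\begin{enumerate}
\item $h_\mu(Q)\leq\#\{i:\theta_i=\mu\}+\#\{i<j:\theta_i\theta_j=\mu\}$.
\item If $I$ is a $g$-invariant ideal, then $\mu$ occurs at least
$h_\mu(Q/I)-h_\mu(Q)$ times as an eigenvalue of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Forgetting the bracket maps $H(Q)$ to $\mathrm{Ext}_{\mathbb Z}(Q,\F_p)$, which
is dual to the $p$-torsion of $Q$. An additively split extension is given by an
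alternating form on $Q/pQ$, so the kernel is a subquotient of
$(\Lambda^2(Q/pQ))^*$. This gives part 1.

If an extension of $Q/I$ splits when pulled back to $Q$, then it is the pushout
of $0\to I\to Q\to Q/I\to0$ along an additive map $I\to\F_p$. So the kernel of
$H(Q/I)\to H(Q)$ is a subquotient of $(I/pI)^*$, which gives part 2.
\end{proof}

\section{Typical pairs}

For a pair $L$ put $V_0=L/(\Phi(L)+S(L))$ and $Z_0=\Phi(L)\cap S(L)$, and let
\[
d^0_\lambda(L)=d_\lambda(V_0),\qquad s^0_\mu(L)=\dim(Z_0\cap S_\mu(L)).
\]
A pair of length $n$ is \emph{$A$-typical}, with eigenvalue
$\lambda\in\F_p^*$, if
\[
d^0_\lambda\geq n/2,\qquad s^0_{\lambda^2}\geq n/4,\qquad
d^0_\lambda+s^0_{\lambda^2}\geq n-A.
\]

\begin{theorem}\label{typical}
For every $\kappa$ there is an $A$ such that, for all large $n$, the pairs of
length $n$ which are not $A$-typical have mass $O(p^{2n^3/27-\kappa n^2})$.
\end{theorem}

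We begin with a form of a lemma of Sims (compare
\cite[Proposition 5.2]{BNV}).

\begin{lemma}\label{chain}
Let $V,W$ be $\F_p$-spaces of dimension at most $n$, with a linear map
$\pi:V\to W$ and an alternating map $V\times V\to W$. For $U\leq V$ put
$B(U)=\pi U+[U,U]$. Suppose that $B(V)=W$, and let $\sigma$ be the least
dimension of a subspace $U$ with $B(U)=W$. If $p$ is large in terms of $n$, then
$V$ has a basis $v_1,v_2,\ldots$ for which the spaces
$B_j=B(\langle v_1,\ldots,v_j\rangle)$ satisfy $B_\sigma=W$ and
$\dim B_j\geq j-1$ for $j\leq\sigma$. Also
$\dim W/B(U)\geq\sigma-\dim U-1$ for every $U\leq V$.
\end{lemma}

\begin{proof}
First let the coordinates of the $v_j$ be independent indeterminates. Suppose
that $B_{j+1}=B_j$, where $j\geq1$. Since $v_{j+1}$ is generic over
$v_1,\ldots,v_j$, we have $\pi V+[v_1,V]\leq B_j$. Interchanging $v_1$ and
$v_{j+1}$ gives $[v_{j+1},V]\leq B_{j+1}=B_j$, and so $[V,V]\leq B_j$. Thus the
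$B_j$ increase strictly until they reach $W$. Also $B_\sigma=W$, since this
holds for some specialization. For large $p$ we can specialize to a basis over
$\F_p$ without changing these dimensions. In particular $\sigma\leq\dim W+1$.
Applying this inequality to $W/B(U)$ gives the last statement.
\end{proof}

\begin{lemma}\label{count}
There are constants $\eta>0$ and $C$ such that, for all large $n$ and all $w$,
the number of Lie rings of length $n$ with $\ell(\Phi(L)/Z_0)=w$ is
$O(p^{2n^3/27-\eta wn^2+Cn^2})$.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi(L)$ and $\Phi_2=p\Phi+[\Phi,L]$. Apply Lemma \ref{chain} to
$V=L/\Phi$ and $W=\Phi/\Phi_2$, with $\pi$ induced by multiplication by $p$. Put
$d=\dim V$, $u=\dim W$, $z=\ell(\Phi_2)$ and $m=u+z=n-d$. Lift the basis to
generators $x_1,\ldots,x_d$, and let $L_j$ be the subring generated by
$x_1,\ldots,x_j$.

We have $\Phi\leq L_\sigma$. To see this, pass to the graded Lie algebra over
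$\F_p[\pi]$ associated with the lower exponent-$p$ central series. The
subalgebra generated by $v_1,\ldots,v_\sigma$ contains everything of degree
two. So it is invariant under the derivations $\ad v$ for $v\in V$, and hence
contains everything of degree at least two.

Note also that $\ad x_1,\ldots,\ad x_j$ determine $L_j$, and determine $\ad x$
for all $x\in L_j$. We now count brackets on a fixed additive group in two
ways. Choosing a subgroup, or a list of at most $n$ elements, costs a factor of
at most $p^{n^2}$.

\medskip\noindent\emph{First count.} This follows Sims. Choose the $x_i$.
Choose a composition series of $\Phi$ which passes through the terms of the
lower exponent-$p$ central series and the preimages of the $B_j$, and an
element $b$ generating each factor. The bracket is determined by
\begin{itemize}
\item[(a)] the elements $[x_i,x_j]$;
\item[(b)] the elements $[x_j,b]$ with $j\leq\sigma$, where $b$ either lies in
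$\Phi_2$ or lies outside the preimage of $B_{j-1}$.
\end{itemize}
Indeed, these elements $b$ together with $L_{j-1}$ and the $x_i$ generate $L$
additively, so $\ad x_j$ is determined inductively for $j\leq\sigma$. This
determines the bracket on $\Phi\times L$, and (a) gives the rest.

Put $y=\max(\sigma-1,0)$ and $v=m-y$, so that $y\leq\min(d,u)$, $z\leq v$ and
$d+y+v=n$. The composition series is central, so the number of choices in (b)
is $p$ to a power at most
\begin{align*}
\sum_{j\leq\sigma}\bigl(\tfrac12z^2+(u-j+2)z\bigr)
&=\tfrac12yz(2v+y-z)+O(n^2)\\
&\leq\tfrac12yv(v+y)+O(n^2).
\end{align*}
For (a), fix a small $\delta>0$ and divide the generators into at most
$2/\delta$ blocks of size at most $\delta n$. For the span $U$ of each two
blocks, choose the preimage of $B(U)$ in $\Phi$. By Lemma \ref{chain} it has
length at most $v+2\delta n+1$. So the total exponent is at most
\[
\tfrac12v(d^2+y^2+yv)+\delta n^3+O_\delta(n^2).
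\]
For fixed $v$ the first term is convex in $y$ on $0\leq y\leq(n-v)/2$. At $y=0$
it is $v(n-v)^2/2\leq2n^3/27$, with equality only for $v=n/3$. At the other end
it is $nv(n-v)/4\leq n^3/16$. So it attains the value $2n^3/27$ only at $y=0$,
$v=n/3$. By compactness, and taking $\delta$ small, there is an $\eta>0$ such
that for large $n$ all but $O(p^{(2/27-\eta)n^3})$ of the Lie rings satisfy
\begin{equation}\label{range}
\sigma\leq n/100,\qquad m\leq n/3+n/100.
\end{equation}
Since $w\leq n$, the exceptions are within the required bound.

\medskip\noindent\emph{Second count.} Assume (\ref{range}). Let $C_i$ consist
of the elements of $\Phi$ which are killed by $p$ and commute with
$x_1,\ldots,x_i$. (The centralizer of Sims's subgroup is also used in
\cite{LQ}.) Then $C_d=Z_0$. Reorder $x_{\sigma+1},\ldots,x_d$ so that
$C_\sigma,C_{\sigma+1},\ldots$ decrease strictly until they reach $Z_0$. Then
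$C_{\sigma+w}=Z_0$. Note that $d-\sigma-w\geq3n/10$.

Choose the $x_i$, $\Phi$ and $Z_0$. For each $j\leq\sigma$ choose the map
$\Phi/Z_0\to\Phi$ induced by $\ad x_j$, in at most $p^{wm}$ ways. Choose each
$[x_i,x_j]$ with $i<j$ and $i\leq\sigma+w$, in at most $p^m$ ways. These choices
determine $\ad x_1,\ldots,\ad x_\sigma$, hence the bracket on $\Phi\times L$,
and hence $\ad x_l$ for $l\leq\sigma+w$. For the remaining $i<j$ we therefore
know $p[x_i,x_j]=[px_i,x_j]$ and
\[
[x_l,[x_i,x_j]]=[[x_l,x_i],x_j]+[x_i,[x_l,x_j]]\qquad(l\leq\sigma+w).
\]
So $[x_i,x_j]$ is determined modulo $Z_0$, which has length $m-w$. For large
$n$ the total exponent is at most
\[
m\binom d2-w\binom{d-\sigma-w}2+\sigma wm+O(n^2)
\leq\frac{2n^3}{27}-\frac{wn^2}{30}+O(n^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{typical}]
In this proof constants may depend on $\kappa$. By Lemma \ref{count} we may
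assume that $w=O(1)$. Choose the additive group, $g$, $\Phi(L)$, $S(L)$, the
bracket modulo $Z_0$, and the bracket on $(\Phi(L)/Z_0)\times L$. There are
$p^{O(n^2)}$ choices. Two brackets giving the same data differ by a
$g$-equivariant linear map $\Lambda^2V_0\to Z_0$. So we may discard all data
for which the space of equivariant maps has dimension less than
$2n^3/27-\kappa'n^2$, where $\kappa'$ is a suitable constant. We show that the
remaining pairs are typical. (A similar rank estimate appears in
\cite[Section 3]{SX}.)

Let $d=\dim V_0$ and $s=\dim Z_0$, so that $d+s\leq n$. The inequality
$s\binom d2\geq2n^3/27-\kappa'n^2$ gives $d+s=n-O(1)$ and $d=2n/3+o(n)$.
Moreover the equivariant maps have codimension $O(n^2)$ in the space of all
linear maps. Work over $\overline{\F}_p$. Filtering $Z_0$ shows that this
codimension is at least the sum of the ranks of $\Lambda^2g-\mu$ on
$\Lambda^2V_0$, taken over the $s$ eigenvalues $\mu$ of $Z_0$. So for some
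$\mu$ this rank is $O(n)$.

Choose $\lambda$ to minimize the rank $r$ of $g-\lambda$ on $V_0$. An invariant
full flag $(U_i)$ in $V_0$ gives a filtration of $\Lambda^2V_0$ with factors
$U_{i-1}\otimes(U_i/U_{i-1})$. On this factor $\Lambda^2g-\mu$ has rank at least
$r-(d-i+1)$. Hence $\binom r2=O(n)$, and $r=o(n)$. In particular $\lambda$ has
multiplicity greater than $d/2$, so $\lambda\in\F_p^*$.

By the Jordan form there is an invariant decomposition $V_0=E\oplus E'$ with
$g=\lambda$ on $E$ and $\dim E\geq d-2r$. The summand $\Lambda^2E$ shows that
$\mu=\lambda^2$. The summand $E\otimes E'$ then gives $(d-2r)r=O(n)$, so
$r=O(1)$. Finally, if $g-\lambda^2$ has rank $r'$ on $Z_0$, then the maps from
$\Lambda^2E$ contribute at least $r'\binom{d-2r}2$ to the codimension. So
$r'=O(1)$. Since $d^0_\lambda=d-r$ and $s^0_{\lambda^2}=s-r'$, the result
follows.
\end{proof}

\section{The weighted counts}

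For an $\F_p$-space $J$ of dimension $j$ put $\mob(J)=(-1)^jp^{\binom j2}$. We
use Weisner's identity in the following form. If $z$ is a non-zero vector in a
finite space, and $F$ is a function on subspaces with
$F(J)=F(J+\langle z\rangle)$, then
\begin{equation}\label{weisner}
\sum_J\mob(J)F(J)=0.
\end{equation}
This holds because a $j$-dimensional space containing $z$ has $p^{j-1}$
hyperplanes which avoid $z$.

Let $\Lambda_k$ be the set of tuples $\bl=(\lambda_1,\ldots,\lambda_k)$ in
$\F_p^*$ whose squares are distinct. Let $\bD$ and $\bs$ be $k$-tuples of
non-negative integers, with sums $|\bD|$ and $|\bs|$. For a pair $L$ define
\[
\tau_{\bl}(L;\bD,\bs)=\sum\ \prod_{i=1}^k\mob(Z_i'/Z_i).
\]
Here the sum is over all choices of subspaces
$Z_i\leq Z_i'\leq S_{\lambda_i^2}(L)$ such that, with $Z'=\bigoplus Z_i'$,
\[
\dim Z_i=s_i,\qquad D_{\lambda_i}(L/Z')=D_i\qquad(1\leq i\leq k).
\]
Clearly $\tau=O(p^{3n^2})$ if $L$ has length $n$. Summing over the isomorphism
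classes of pairs of length $n$, we put
\[
T_{\bl}(n;\bD,\bs)=\sum_L\frac{\tau_{\bl}(L;\bD,\bs)}{|\Aut L|}.
\]
For $k=0$ we have $\tau=1$, and $T=f_{c,e}(p,n)$ for $p>n$.

\begin{lemma}\label{tau}
\begin{enumerate}
\item Summing $\tau_{\bl}(L;\bD,\bs)$ over $D_k$ and $s_k$ gives the value of
$\tau$ with the last entries of $\bl,\bD,\bs$ deleted.
\item If $\tau_{\bl}(L;\bD,\bs)\neq0$, then $D_i\geq d^0_{\lambda_i}(L)$ and
$s_i\geq s^0_{\lambda_i^2}(L)$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 holds because the sum of $\mob(Z_k'/Z_k)$ over all $Z_k\leq Z_k'$
vanishes unless $Z_k'=0$. The bound on $D_i$ holds because $Z'\leq S(L)$. If
$s_i<s^0_{\lambda_i^2}(L)$, then each $Z_i$ omits some
$z\in\Phi(L)\cap S_{\lambda_i^2}(L)$. Adjoining $z$ to $Z_i'$ changes none of
the numbers $D_{\lambda_j}(L/Z')$, so the sum over $Z_i'$ vanishes by
(\ref{weisner}).
\end{proof}

The reason for using these signed weights is that they give an exact formula.

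\begin{theorem}\label{poly}
Fix an integer $b\geq-1$, and fix $D_i,s_i$ for $i<k$. For each $p$ and each
$\bl\in\Lambda_k$ there is a Laurent polynomial $P$ in two variables, with
exponents bounded independently of $p$ and $\bl$, such that
\[
T_{\bl}(b+D+s;\bD,\bs)=\frac{p^{s\binom D2}}{\gamma_D\gamma_s}\,P(p^D,p^s)
\]
for all $D=D_k\geq0$ and all $s=s_k\geq0$.
\end{theorem}

The left hand side vanishes if $b<-1$. By symmetry the theorem holds for any
coordinate in place of the last.

For the rest of this section write $\lambda=\lambda_k$ and $\mu=\lambda^2$. The
largest $t$ for which $\F(\lambda)^t$ is a direct factor of a pair $Q$ is the
rank of the evaluation pairing between $S_\lambda(Q)$ and
$\Hom(Q,\F(\lambda))$. Call $\ell(Q)-t$ the \emph{reduced length} of $Q$. It is
the same for $Q$ and $Q\times\F(\lambda)$.

\begin{lemma}\label{core}
For each $l$ there is a $B$ with the following property. Let $L$ be a pair, let
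$Z\leq S_\mu(L)$, and let $Q=L/Z$. Suppose that $Q/I\cong\F(\lambda)^d$, where
$\ell(I)\leq l$. Then either $Q$ has reduced length at most $B$, or
$[L,L]\cap S_\mu(L)$ is not contained in $Z$.
\end{lemma}

\begin{proof}
The space $\{x\in Q:px=0,\ gx=\lambda x\}$ has index at most $p^{2l}$ in $Q$.
It has a subspace $C$ of codimension at most $l^2$ such that $[C',C']=[C,C]$
for every $C'\leq C$ of codimension at most $l$. Indeed, each passage to a
subspace violating this condition lowers the length of $[C,C]\leq I$. Note that
the centralizer of any element of $Q$ has index at most $p^l$.

Suppose that $[C,C]=0$, and put $q=2l+l^2$. Then $Q$ is generated by $C$ and
$q$ further elements, whose common centralizer in $C$ lies in $S_\lambda(Q)$.
So $S_\lambda(Q)$ has index at most $p^{q(l+1)}$. Its image in $Q/I$ shows that
the reduced length is at most $B=q(l+1)+l$.

Otherwise take $0\neq z=\sum[x_i,y_i]$ with $x_i,y_i\in C$. Lift these elements
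to $L$, and put $\tilde z=\sum[\tilde x_i,\tilde y_i]\notin Z$. Since $Z$ is
central, $p\tilde z=0$ and $g\tilde z=\mu\tilde z$. Given $\tilde v\in L$, we
can also write $z$ as a sum of brackets of elements of $C$ which commute with
the image of $\tilde v$. The corresponding lift of $z$ commutes with $\tilde v$
by the Jacobi identity, and differs from $\tilde z$ by an element of $Z$. So
$\tilde z$ is central, and lies in $[L,L]\cap S_\mu(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
For a term of $T$, put $Q=L/Z_k$ and $Y=Z'/Z_k$. Then $Y$ is a sum of subspaces
$Y_i\leq S_{\lambda_i^2}(Q)$. The pair $Q$ has length $b+D$ and maps onto
$\F(\lambda)^{D-\varepsilon_\lambda}$, so Lemma \ref{core} applies with
$l=b+1$. If $Q$ has reduced length greater than $B$, then the sum over $Z_k'$
vanishes by (\ref{weisner}). We discard these terms. After summing over the
$Z_i$ with $i<k$, each triple $(L,Z_k,Z')$ carries a weight $\omega(Y)$ which
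depends only on the dimensions of the $Y_i$ and on the fixed data.

Let $\mathcal E(Q,Y)$ be the vector space of classes of central extensions of
pairs $0\to\F(\mu)\to E\to Q\to0$ in which, for each $i$, every element of
$Y_i$ lifts to $S_{\lambda_i^2}(E)$. For $i<k$ these lifts are unique, since
$\lambda_i^2\neq\mu$. Put
\[
\chi(Q,Y)=\dim\mathcal E(Q,Y)-d_\mu(Q).
\]
Extensions by $\F(\mu)^s$ with the same lifting property are classified by
$\mathcal E(Q,Y)^s$, and each has automorphism group $\Hom(Q,\F(\mu))^s$. So the
triples $(L,Z_k,Z')$ which give rise to $(Q,Y)$ have mass
\begin{equation}\label{mass}
\frac{p^{s\chi(Q,Y)}}{\gamma_s\,|\Aut(Q,Y)|}.
\end{equation}

Write $Q=K\times R$ with $Y\leq K$, $R=\F(\lambda)^t$ and $t$ maximal.
Maximality means that the pairing between $S_\lambda(K)$ and
$\Hom(K/Y,\F(\lambda))$ is zero. So $S_\lambda(K)$ is the radical of the
corresponding pairing for $(Q,Y)$, and the component $R\to R$ of an
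automorphism of $(Q,Y)$ is invertible. The automorphism therefore factors
uniquely into a shear by a homomorphism $K/Y\to R$, an element of
$\Aut(K,Y)\times\Aut R$, and a shear by a homomorphism $R\to S_\lambda(K)$.
Hence
\[
|\Aut(Q,Y)|=|\Aut(K,Y)|\,\gamma_t\,p^{at},\qquad
a=d_\lambda(K/Y)+\dim S_\lambda(K).
\]
The same factorization applied to isomorphisms shows that $(K,Y)$ is unique up
to isomorphism. If $D_0=D_\lambda(K/Y)$ then $t=D-D_0$.

An extension of $K\times R$ is given by its restrictions to $K$ and $R$ and by
the commutator map between them, which is an arbitrary element of
$\Hom(K,\F(\lambda))^t$. The lifting property holds exactly when it holds over
$K$ and the commutator map kills $Y$. An extension of $R$ is given by an
alternating form, together with the linear maps induced by $g-1$ (if
$\lambda=1$) and by $p$ (if $\varepsilon_\lambda=1$). So
$\chi(R,0)=\binom t2+\varepsilon_\lambda t$, and
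\[
\chi(Q,Y)=\chi(K,Y)+D_0t+\binom t2=\chi(K,Y)-\binom{D_0}2+\binom D2.
\]

The $(K,Y)$ to be considered are those with zero pairing, with $K$ of reduced
length at most $B$, with $\ell(K)=b+D_0$, and with $D_{\lambda_i}(K/Y)=D_i$ for
$i<k$. These conditions involve neither $D$ nor $s$. They imply that
$\ell(Y)\leq b+1$, and so $\ell(K)\leq B+b+1$. For $D\geq D_0$, formula
(\ref{mass}) shows that $(K,Y)$ contributes $p^{s\binom D2}/(\gamma_D\gamma_s)$
times
\[
\frac{\omega(Y)}{|\Aut(K,Y)|}\;
p^{s\left(\chi(K,Y)-\binom{D_0}2\right)}\;p^{(D_0-a)(D-D_0)}
\prod_{i=0}^{D_0-1}(p^D-p^i).
\]
This expression vanishes for $0\leq D<D_0$, so it is correct for all $D\geq0$.
It is a Laurent polynomial in $p^D$ and $p^s$ with bounded exponents, and we
take $P$ to be the sum of these over $(K,Y)$.
\end{proof}

\section{An asymptotic expansion}

Let $P$ be a Laurent polynomial in two variables with exponents in a fixed
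finite set, whose coefficients are functions of $p$ of at most polynomial
growth. We show how to recover $P$ from the sums
\[
\Theta_P(N)=\sum_{D+s=N}\frac{p^{s\binom D2}}{\gamma_D\gamma_s}\,P(p^D,p^s).
\]
We use Euler's identity
\[
\psi(z)=\prod_{i\geq1}(1-zp^{-i})
=\sum_{m\geq0}\frac{(-z)^m}{(p-1)(p^2-1)\cdots(p^m-1)}.
\]

\begin{lemma}\label{expansion}
Fix $\rho\in\{0,1,2\}$. There are $\K$-linear forms $\varphi_r$ $(r\geq r_0)$
in the coefficients of $P$, which span the space of all such forms, with the
following property. For each $r$ there is a $C_r$ such that, for all large $M$,
\[
\frac{\psi(1)^2\,\Theta_P(3M+\rho)}{p^{2M^3+(2\rho-6)M^2}}
=\sum_{r'\leq r}\varphi_{r'}(P)\,p^{-r'M}+O(p^{C_r-(r+1)M}).
\]
\end{lemma}

\begin{proof}
Put $s=M+j$ and $D=2M+i$, where $i=\rho-j$. We have
$1/\gamma_D=p^{-D^2}\psi(p^{-D})/\psi(1)$, and
\[
s\binom D2-D^2-s^2=2M^3+(2\rho-6)M^2-\alpha(j)M+\beta(j),
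\]
where, as $|j|\to\infty$,
\begin{align*}
\alpha(j)&=4i+3j-2ij-\tbinom i2=\tfrac32j^2+O(|j|),\\
\beta(j)&=j\tbinom i2-i^2-j^2=\tfrac12j^3+O(j^2).
\end{align*}
Define $\varphi_r(P)$ to be the coefficient of $x^r$ in the formal Laurent
series
\begin{equation}\label{series}
\sum_{j\in\mathbb Z}x^{\alpha(j)}p^{\beta(j)}
P(x^{-2}p^i,x^{-1}p^j)\,\psi(x^2p^{-i})\,\psi(xp^{-j}).
\end{equation}
Only finitely many terms contribute to each coefficient. The left hand side in
the lemma is the sum of the terms with $-M\leq j\leq2M+\rho$, evaluated at
$x=p^{-M}$. In this range $\beta(j)\leq(2M+2)\binom i2$. So
$-\alpha(j)M+\beta(j)\leq-Mj^2/4$ once $M$ and $|j|$ exceed an absolute
constant. Since $|P(p^D,p^s)|\leq p^{O(M)}$, the terms with $|j|$ larger than a
constant depending on $r$ are absorbed by the error term. Truncating Euler's
series in the other terms gives the expansion.

It remains to show that (\ref{series}) is non-zero when $P\neq0$ has
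coefficients in $\K$. Write $\deg$ for the degree of a rational function of
$p$. The substitution $P(x^{-2}p^\rho y^{-1},x^{-1}y)$ takes distinct monomials
to distinct monomials. So its lowest term in $x$ is $x^aP_0(y)$ with
$P_0\neq0$. Let $J$ be a large positive integer, and consider the coefficient
of $x^{\alpha(J)+a}$. The term $j=J$ contributes $p^{\beta(J)}P_0(p^J)$, of
degree $\beta(J)+O(J)$.

Any other $j$ which contributes has $\alpha(j)\leq\alpha(J)$. So $j<J$,
$|j|\leq J+O(1)$ and $\beta(j)\leq\beta(J-1)$. The coefficients of
$\psi(zp^{-l})$ have degrees $-lm-m(m+1)/2$. These are at most $0$ if $l\geq0$,
and at most $l^2/2$ if $l<0$. At most one of $i,j$ is negative, so the
contribution of $j$ has degree at most
\[
\beta(J-1)+\tfrac12J^2+O(J)=\beta(J)-J^2+O(J).
\]
Hence the contribution of $J$ cannot cancel.
\end{proof}

\section{Recovering the weighted counts}

Fix an infinite set $\cN$ of positive integers contained in one residue class
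modulo $3$, and write $f_n$ for the function $p\mapsto f_{c,e}(p,n)$. We
identify functions which agree for all large $p$, so that they form a vector
space over $\K$. Let $\cS$ be the subspace of functions $F$ such that
\begin{itemize}
\item[(i)] for every $R$, $F$ is within $O(p^{-R})$ of a $\K$-linear
combination of the $f_n$ with $n\in\cN$;
\item[(ii)] for all large $n\in\cN$, $F$ is a $\K$-linear combination of
functions which can be read off from $f_n$.
\end{itemize}
Both parts of Theorem \ref{main} follow if we show that $N_X\in\cS$ for every
choice of $\cN$.

Call $F$ \emph{integral} if $rF$ is integer valued for some non-zero $r\in\K$.
The integral functions form a $\K$-space. It contains every sum of
$T_{\bl}(n;\bD,\bs)$ over a set of tuples $\bl$, because $|\Aut L|$ divides
$p^{n^2}\gamma_n$. An integral function $F$ lies in $\cS$ if either of the
following holds.
\begin{itemize}
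\item[(C1)] For every $R$, $F$ is within $O(p^{-R})$ of an element of $\cS$.
\item[(C2)] There are $G_1,\ldots,G_t\in\cS$ such that, for every $R$ and all
large $n\in\cN$, $F$ is within $O(p^{-R})$ of a $\K$-linear combination of
$f_n,G_1,\ldots,G_t$.
\end{itemize}
In each case (i) is immediate, and (ii) follows by taking $R>\deg r$ and
rounding to get $rF$.

\begin{theorem}\label{recover}
For all $k\geq1$ and all $n,\bD,\bs$, the function
$\sum_{\bl\in\Lambda_k}T_{\bl}(n;\bD,\bs)$ lies in $\cS$.
\end{theorem}

\begin{proof}
We use induction on $k$. Fix $D_i,s_i$ for $i<k$, and let $F_n$ be the
corresponding sum over $\Lambda_{k-1}$ at length $n$. Thus $F_n=f_n$ if $k=1$,
and $F_n\in\cS$ if $k>1$. Let $P_b$ be the sum over $\Lambda_k$ of the Laurent
polynomials in Theorem \ref{poly}. By interpolation its coefficients are
$\K$-linear combinations of the sums in the statement, so they are integral and
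of polynomial growth. We have to show that they lie in $\cS$.

We claim that, given $\kappa$, for every large $A$ and all large $n$,
\begin{equation}\label{approx}
F_n=\sum_{b=-1}^A\Theta_{P_b}(n-b)+O(p^{2n^3/27-\kappa n^2}).
\end{equation}
The sum on the right is the sum of $T_{\bl}(n;\bD,\bs)$ over $\bl\in\Lambda_k$
and $D_k+s_k\geq n-A$. By Theorem \ref{typical}, applied with $\kappa+4$, pairs
which are not $A$-typical contribute only to the error term on either side. So
let $L$ be $A$-typical with eigenvalue $\lambda$, and fix
$\lambda_1,\ldots,\lambda_{k-1}$.

If $\lambda^2=\lambda_i^2$ for some $i<k$, then $L$ contributes nothing to
either side by Lemma \ref{tau}(2), since $s_i<n/4$. Otherwise $\lambda_k=\lambda$
is allowed. For this choice Lemma \ref{tau}(2) shows that all non-zero terms
have $D_k+s_k\geq n-A$, and Lemma \ref{tau}(1) shows that they add up to the
contribution on the left. If $\lambda_k\neq\lambda$, then in any term $L/Z'$
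has length at most $n-s_k$ and maps onto the product of at least $D_k-1$ copies
of $\F(\lambda_k)$ and at least $n/2$ copies of $\F(\lambda)$. So
$D_k+s_k\leq n/2+1$, and these terms do not occur on the right. This proves
(\ref{approx}).

Now we use induction on $b$. For $n\in\cN$ write $n-b=3M+\rho$, where $\rho$ is
independent of $n$, and put
\[
E=2M^3+(2\rho-6)M^2=\frac{2n^3}{27}-\Bigl(\frac23+\frac{2b}9\Bigr)n^2+O(n).
\]
Take $\kappa=2+2b/9$ and $A\geq b$ in (\ref{approx}). By Lemma \ref{expansion},
the terms with index greater than $b$ are $O(p^{E-n^2/5})$ for large $n$, and
so is the error term. Applying the lemma to the term with index $b$ gives
\begin{align*}
\varphi_r(P_b)={}&p^{rM-E}\psi(1)^2
\Bigl(F_n-\sum_{b'<b}\Theta_{P_{b'}}(n-b')\Bigr)\\
&-\sum_{r'<r}p^{(r-r')M}\varphi_{r'}(P_b)+O(p^{C_r-M}).
\end{align*}
For each $n$ we may replace $\psi(1)$ by a sufficiently long partial product,
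which lies in $\K$. The main term is then a $\K$-linear combination of $F_n$,
the coefficients of the $P_{b'}$ with $b'<b$, and the $\varphi_{r'}(P_b)$ with
$r'<r$. Apart from $F_n$, this is a finite list of functions independent of
$n$, and they lie in $\cS$ by induction on $b$ and on $r$. Since $M\to\infty$
with $n$, we get $\varphi_r(P_b)\in\cS$, by (C2) if $k=1$ and by (C1) if $k>1$.
The forms $\varphi_r$ span all linear forms, so every coefficient of $P_b$ lies
in $\cS$.
\end{proof}

\section{Relations between the eigenvalues}

Suppose that a subset $\Sigma\subseteq\Lambda_k$ is given for each $p$, and
write $T_\Sigma=\sum_{\bl\in\Sigma}T_{\bl}$. We call $\Sigma$ \emph{good} if
$T_\Sigma(n;\bD,\bs)\in\cS$ for all $n,\bD,\bs$. Theorem \ref{recover} says that
$\Lambda_k$ is good.

We first restate this without signs. Let $\Omega_{\bl}(m;\bD,\bh)$ be the mass
of the pairs $Q$ of length $m$ with
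\[
D_{\lambda_i}(Q)=D_i,\qquad h_{\lambda_i^2}(Q)=h_i\qquad(1\leq i\leq k),
\]
and let $\Omega_\Sigma$ be the sum over $\bl\in\Sigma$.

\begin{lemma}\label{equiv}
Fix $\Sigma$, $\bD$ and an integer $a$. The following are equivalent.
\begin{enumerate}
\item $T_\Sigma(n;\bD,\bs)\in\cS$ whenever $n\leq|\bD|+|\bs|+a$.
\item $\Omega_\Sigma(m;\bD,\bh)\in\cS$ whenever $m\leq|\bD|+a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U(n;\bs)$ be the part of $T_\Sigma(n;\bD,\bs)$ coming from the terms with
$Z_i=Z_i'$ for all $i$. Grouping terms according to $Z'$ gives the finite sum
\[
T_\Sigma(n;\bD,\bs)=\sum_{\mathbf j\geq0}U(n;\bs+\mathbf j)
\prod_i(-1)^{j_i}p^{\binom{j_i}2}\binom{s_i+j_i}{j_i}_{\!p},
\]
where the last factor is a Gaussian coefficient. This system is unitriangular,
so statement 1 is equivalent to the same statement for $U$.

Given a pair $Q$, there are $p^{\sum s_ih_i}$ classes of central extensions of
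its Lie ring by $Z'=\bigoplus\F(\lambda_i^2)^{s_i}$ to which $g$ lifts. For
each, the number of lifts equals the number of automorphisms of the extension,
since both equal the number of Lie ring homomorphisms $Q\to Z'$. Hence
\[
\gamma_{s_1}\cdots\gamma_{s_k}\,U(m+|\bs|;\bs)
=\sum_{\bh}p^{\sum s_ih_i}\,\Omega_\Sigma(m;\bD,\bh).
\]
The $h_i$ are bounded in terms of $m$ by Lemma \ref{hbounds}. So by varying
$\bs$ we can solve for the $\Omega_\Sigma$ over $\K$.
\end{proof}

\begin{lemma}\label{relation}
If $\Sigma$ is good and $i,j,l$ are distinct, then
$\Sigma'=\{\bl\in\Sigma:\lambda_i\lambda_j=\lambda_l^2\}$ is good.
\end{lemma}

\begin{proof}
We may take $(i,j,l)=(1,2,3)$. Fix $a\geq0$ and $D_3,\ldots,D_k$, and put
$B=a+2+D_3+\cdots+D_k$. Let $Q$ be counted by $\Omega_{\bl}(m;\bD,\bh)$, where
$m\leq|\bD|+a$. Then $Q$ maps onto
$\F(\lambda_1)^{d_1}\times\F(\lambda_2)^{d_2}$, with $d_i\geq D_i-1$ and with
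kernel of length at most $B$. If $\lambda_1\lambda_2=\lambda_3^2$, then
(\ref{HV}) and Lemma \ref{hbounds}(2) give
\[
h_3\geq(D_1-1)(D_2-1)-B.
\]
Otherwise $\lambda_3^2$ is none of $\lambda_1^2,\lambda_2^2,\lambda_1\lambda_2$,
and Lemma \ref{hbounds}(1) gives
\[
h_3\leq(B+1)m\leq(B+1)(D_1+D_2+B).
\]
These ranges are disjoint when $D_1$ and $D_2$ are both at least some $D^*$. In
that case each $\Omega_{\Sigma'}(m;\bD,\bh)$ is either
$\Omega_\Sigma(m;\bD,\bh)$ or $0$, according to the value of $h_3$. By Lemma
\ref{equiv}, $T_{\Sigma'}(n;\bD,\bs)\in\cS$ whenever $D_1,D_2\geq D^*$ and
$n-|\bD|-|\bs|\leq a$.

Now fix $\bs$, $D_2\geq D^*$ and $n-|\bD|-|\bs|$, and let $D_1$ vary. By Theorem
\ref{poly}, $T_{\Sigma'}$ is a Laurent polynomial in $p^{D_1}$ with bounded
exponents, times a non-zero factor from $\K$. So its value at any $D_1\geq0$ is
a $\K$-linear combination of its values at finitely many $D_1\geq D^*$. This
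removes the restriction on $D_1$. We then remove the restriction on $D_2$ in
the same way. As $a$ was arbitrary, $\Sigma'$ is good.
\end{proof}

Apply the lemma repeatedly to $\Lambda_{M+1}$, with the relations
$\lambda_{j-1}\lambda_{j+1}=\lambda_j^2$. We find that the set of geometric
progressions
\[
\Sigma_M=\{(\zeta,\zeta x,\ldots,\zeta x^M):\ \zeta,x\in\F_p^*,\
x^{2j}\neq1\text{ for }1\leq j\leq M\}
\]
is good. Let $\vartheta_M(p)$ be the number of values of $x$ which occur.

\section{Counting points and lines}

Let $m_1,\ldots,m_N\in\{1,2\}$, with at least eleven of the $m_i$ equal to $1$.
Let $r_{ij}$ be non-negative integers for $i<j$, and put $r_{ii}=m_i$. Let
$C(p)$ be the number of tuples $(A_1,\ldots,A_N)$ of subspaces of $\F_p^3$ with
$\dim(A_i\cap A_j)=r_{ij}$ for all $i\leq j$. These tuples are configurations of
points and lines in the projective plane.

\begin{lemma}\label{config}
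For all large $M$ we have $\vartheta_M\,C\in\cS$.
\end{lemma}

\begin{proof}
Put $k_i=2\cdot10^i$ for $0\leq i\leq N$, and take $M\geq6k_N$. For a tuple in
$\Sigma_M$ the powers $1,x,\ldots,x^M$ are distinct. So if $q$ is a sum of at
most six of the $k_i$, repetitions allowed, then $x^q$ determines the summands.
Put
\[
\xi=\zeta x^{k_0},\qquad\nu_i=\zeta x^{k_i},\qquad
\mu_{ij}=\zeta^2x^{k_0+k_i+k_j}\qquad(1\leq i\leq j\leq N).
\]
Then $\xi$ and the $\nu_i$ are entries of the tuple, while the $\xi\nu_i$ and
the $\mu_{ij}$ are squares of entries. Consider the pairs $Q$ of length
$3+N+\sum m_i$ with
\begin{equation}\label{conditions}
D_\xi=3,\qquad D_{\nu_i}=1,\qquad h_{\xi\nu_i}=3-m_i,\qquad
h_{\mu_{ij}}=r_{ij}.
\end{equation}
Their mass, summed over $\Sigma_M$, is a finite sum of functions
$\Omega_{\Sigma_M}$. So it lies in $\cS$. We now compute it.

\medskip\noindent\emph{The eigenvalues.} The pair $Q$ maps onto
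\[
V=\F(\xi)^{3-\varepsilon_\xi}\times\prod_i\F(\nu_i)^{1-\varepsilon_{\nu_i}},
\]
and at most one of the $\varepsilon$'s is non-zero. In every case (\ref{HV})
gives $h_{\xi\nu_i}(V)\geq3$. By Lemma \ref{hbounds}(2), the kernel has the
eigenvalue $\xi\nu_i$ at least $m_i$ times. Together with the eigenvalues of
$V$, this accounts for all the eigenvalues of $Q$, with one exception $\theta$
if some $\varepsilon$ is non-zero.

We show that $\zeta=1$. If $m_i=1$ then $h_{\mu_{ii}}>0$. So by Lemma
\ref{hbounds}(1), $\mu_{ii}$ is a member of the list of eigenvalues, or the
product of two members in different positions. This gives an expression
\[
\mu_{ii}=\zeta^a\theta^\delta x^{q_i},\qquad0\leq a\leq4,\quad\delta\in\{0,1\},
\]
where $q_i$ is a sum of $a$ of the $k$'s. There are ten possibilities for
$(a,\delta)$, so two indices $i\neq j$ with $m_i=m_j=1$ give the same one. Then
$x^{2k_i+q_j}=x^{2k_j+q_i}$, and so $k_i$ occurs twice in $q_i$. The only
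members of the list which contribute $k_i$ to $q_i$ are $\nu_i$ and $\xi\nu_i$,
each at most once. Hence $\mu_{ii}=\nu_i\cdot\xi\nu_i=\zeta\mu_{ii}$, and
$\zeta=1$. It follows that none of $\xi,\nu_1,\ldots,\nu_N$ equals $1$, so
there is no exceptional eigenvalue.

\medskip\noindent\emph{The structure of $Q$.} Decompose $Q$ into generalized
eigenspaces
\[
Q=U\oplus\bigoplus_i\langle y_i\rangle\oplus\bigoplus_iW_i
\]
for the eigenvalues $\xi$, $\nu_i$ and $\xi\nu_i$. The first two kinds map
injectively into $V$, so $U\cong\F(\xi)^3$ and
$\langle y_i\rangle\cong\F(\nu_i)$. Also $\ell(W_i)=m_i$. Eigenvalues multiply
under the bracket, so the only non-zero brackets between summands are
$[U,y_i]\leq W_i$. Each bilinear form on $U\times\langle y_i\rangle$ defines a
class in $H(Q)$ with eigenvalue $\xi\nu_i$, and this class is zero only if the
form factors through the bracket. So
$3-m_i=h_{\xi\nu_i}\geq3-\dim[U,y_i]$, and therefore $[U,y_i]=W_i$.

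Thus $Q$ is a Lie algebra over $\F_p$ on which $g$ is diagonalizable, defined
by surjections $U\otimes\langle y_i\rangle\to W_i$. Let $A_i\leq U^*$ be the
annihilator of the kernel of $u\mapsto[u,y_i]$, so that $\dim A_i=m_i$.

\medskip\noindent\emph{The intersections.} Conversely, let $\zeta=1$ and define
$Q$ by any such surjections. The first two conditions in (\ref{conditions})
hold. Let $\mu$ be $\xi\nu_i$ or $\mu_{ij}=\xi\nu_i\nu_j$. In a central
extension of $Q$ by $\F(\mu)$, multiplication by $p$ induces a homomorphism of
pairs $Q\to\F(\mu)$, which must be zero. All central extensions of $Q$ have
class at most $3\leq c$. So $h_\mu(Q)$ can be computed from the ordinary Lie
algebra cocycles with eigenvalue $\mu$.

For $\mu=\xi\nu_i$ the cocycles are the forms on $U\times\langle y_i\rangle$,
and the coboundaries correspond to $A_i$. So $h_\mu=3-m_i$. For $\mu=\mu_{ij}$
there are no non-zero coboundaries. If $i<j$, an alternating form $\beta$ with
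this eigenvalue is specified by the two linear functions
\[
u\mapsto\beta([u,y_i],y_j),\qquad u\mapsto\beta([u,y_j],y_i),
\]
which are arbitrary elements of $A_i$ and $A_j$. The only non-trivial Jacobi
conditions are those on $u,y_i,y_j$, and they say that the two functions are
equal. If $i=j$ there is one function and no condition. In both cases
\[
h_{\mu_{ij}}(Q)=\dim(A_i\cap A_j).
\]

So for $\zeta=1$ and each admissible $x$, there are $C(p)\prod\gamma_{m_i}$
tuples of surjections satisfying (\ref{conditions}). Isomorphisms of pairs are
changes of basis in the eigenspaces, and these form a group of order
$\gamma_3\gamma_1^N\prod\gamma_{m_i}$. The total mass is therefore
$\vartheta_M(p)C(p)/(\gamma_3\gamma_1^N)$, and the lemma follows.
\end{proof}

Now let $X$ be any system of equations, written as equalities between
polynomials with non-negative coefficients. We encode it by von Staudt's
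method. Take four points, no three collinear, and their joining lines. There
are $|\mathrm{PGL}(3,p)|$ choices. Each gives affine coordinates in which the
points are $(0,0)$, $(1,1)$ and the points at infinity on the two axes.
Represent each variable by a point of the horizontal axis which is not on the
line at infinity.

The parallel to an affine line through an affine point is obtained by one
intersection with the line at infinity and one join. So we can construct
$(1,0)$, $(0,1)$ and the horizontal line through $(0,1)$. Given $(a,0)$ we can
then construct $(a,1)$, and we can construct $(0,a)$ using the parallel to the
line joining $(1,0)$ and $(0,1)$. Given also $(b,0)$, draw the parallels through
$(a,1)$ and $(0,a)$ to the line joining $(0,1)$ and $(b,0)$. They meet the
horizontal axis in $(a+b,0)$ and $(ab,0)$.

Whatever the values of $a$ and $b$, every step joins two distinct points or
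intersects two distinct lines. So each new point or line is uniquely determined
by two incidences. We construct both sides of each equation in this way, and
require the two resulting points to coincide. We also add eleven copies of the
origin. The number of configurations obtained is $|\mathrm{PGL}(3,p)|\,N_X(p)$.

All the conditions prescribe dimensions of pairwise intersections. Summing over
the dimensions which have not been prescribed expresses this number as a finite
sum of functions $C(p)$. By Lemma \ref{config}, $\vartheta_MN_X\in\cS$ for all
large $M$.

Finally we remove the factor $\vartheta_M$. We have $\vartheta_M=p-1-N_{Y_1}$,
where $Y_1$ is the equation $\prod_{j=1}^M(x^{2j}-1)=0$ in a new variable. So
$N_X-N_{X\times Y_1}/(p-1)\in\cS$. Apply the same argument to $X\times Y_1$, and
continue. For every $t$ we get
\[
N_X-\frac{N_XN_{Y_1}\cdots N_{Y_t}}{(p-1)^t}\in\cS,
\]
where each $N_{Y_i}$ is a bounded function of $p$. Since $N_X$ has polynomial
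growth, (C1) gives $N_X\in\cS$, and Theorem \ref{main} is proved.

\end{document}
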